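\documentclass[12pt]{article}
\usepackage[margin=90pt]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{label=(\arabic*)}

\newcommand{\G}{\mathcal G}
\newcommand{\Gcb}{\mathcal G_{\mathrm{cb}}}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\Up}{Up}
\DeclareMathOperator{\Far}{Far}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}

\title{Lifts of outer actions of amenable and one-ended groups}
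\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every outer action of a countable amenable group on a countable Borel equivalence relation has a class-bijective lift, solving a problem of Frisch, Kechris and Shinko. We also lift all outer actions of many one-ended non-amenable groups, including surface groups and one-relator groups with large torsion. As a consequence we obtain treeable groups that are not strongly treeable, answering a question of Gaboriau.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Outer actions}

Let $E$ be a \textbf{countable Borel equivalence relation (CBER)} on a standard Borel space $X$. Write $\Aut_B(E)$ for the group of Borel permutations of $X$ that permute the $E$-classes, $\Inn_B(E)$ for the subgroup fixing every class, and $\Out_B(E)$ for the quotient. An \textbf{outer action} of a countable group $G$ is a morphism $G\to\Out_B(E)$. It induces an action of $G$ on $X/E$. A \textbf{lift} of it is a morphism $G\to\Aut_B(E)$ projecting to it, and lifts of single elements are defined in the same way. A lift is \textbf{class-bijective} if $x$ and $[x]_E$ always have the same stabilizer.

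Following \cite{FKS22}, let $\G$ be the class of countable groups all of whose outer actions have a lift, and $\Gcb$ the class of those for which the lift can always be taken class-bijective. A group is \textbf{treeable} if some free probability-measure-preserving (pmp) action of it has an almost everywhere treeable orbit equivalence relation, and \textbf{strongly treeable} if all such actions do.

\subsection{The lifting problem}

Feldman, Sutherland and Zimmer \cite[Theorem 3.4]{FSZ89} lifted outer actions of amenable groups on ergodic pmp relations. In the Borel setting, Frisch, Kechris and Shinko \cite[Theorem 1.3]{FKS22} proved that $\G$ contains the amenable groups and the amalgams of finite groups. They placed in $\Gcb$ the locally finite groups and the amenable groups whose conjugacy relation on subgroups is smooth, and asked whether all amenable groups are in $\Gcb$ \cite[Problem 6.16]{FKS22}. They also showed that groups in $\G$ are treeable.

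Popa \cite{Pop21} solved the parallel problem on II$_1$ factors for amenable groups and their amalgams over a finite subgroup. Popa, Shlyakhtenko and Vaes \cite[Theorem A]{PSV20} treated amenable measured groupoids. Their theorem gives class-bijective lifts for amenable groups almost everywhere with respect to one fixed quasi-invariant measure on the space of ergodic components. To our knowledge, no one-ended non-amenable group was known to have the lifting property in any of these settings.

\subsection{Main results}

We first solve the problem about amenable groups (see Section \ref{sec:amenable}).

\begin{thm}\label{main:amenable}
Every outer action of an amenable group has a class-bijective lift.
\end{thm}

This is optimal among groups that are amenable or contain a non-abelian free group (see Corollary \ref{cor:cb}).

Call elements $w_1,\dots,w_d$ of a free group a \textbf{malnormal family} if none is trivial or a proper power, and $w_j$ is not conjugate to $w_k^{\pm1}$ for $j\ne k$. The next result is proved in Section \ref{sec:groups}.

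\begin{thm}\label{main:groups}
Every outer action of each of the following groups has a lift:
\begin{enumerate}
\item $\langle S\mid w_1^{n_1},\dots,w_d^{n_d}\rangle$, where $S$ is finite, $(w_j)$ is a malnormal family, and the $n_j$ are large enough in terms of this family;
\item Coxeter groups of rank $r$ whose exponents $m_{st}$, $s\neq t$, are large enough in terms of $r$;
\item surface groups, and finitely generated elementarily free groups;
\item hyperbolic groups that split as a finite graph of finitely generated free groups with infinite cyclic edge groups;
\item fundamental groups of countable graphs of amenable groups with finite edge groups;
\item groups with a finite index subgroup in $\G$.
\end{enumerate}
\end{thm}

Item (5) already contains both families of \cite{FKS22}. Items (1)--(4) rest on Theorem \ref{thm:free}, which says that in lifting a free group one may prescribe the lifts of a malnormal family up to inner conjugacy, provided that they have no short orbits. Its closest relatives are the theorem of Lyndon and Mycielski \cite{Lyn90,Myc87} that a word which is not a proper power represents every permutation of an infinite set, and the results of Gaboriau \cite{Gab05} and Alonso \cite{Alo14} that certain cyclic subgroups of free groups are measure free factors.

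It follows that all these groups are treeable. For (3) this was known \cite{Gab05,BTW07,CGMT26}. For (1), (2) and (4) it seems to be new in this generality. Gaboriau \cite[Question VI.2]{Gab00} asked whether treeable groups are strongly treeable; see \cite{CGMT26} for the known cases. The answer is negative (see Section \ref{sec:bernoulli}).

\begin{thm}\label{main:coxeter}
Let $r\ge9$ and let $m$ be large enough in terms of $r$. Then
\[
W=\langle s_1,\dots,s_r\mid s_i^2,\ (s_is_j)^m\ (i\ne j)\rangle
\]
belongs to $\G$, and so is treeable, but its Bernoulli shift on $2^W$ is not treeable.
\end{thm}

A Bernoulli shift is also one of the two actions in the recent counterexample to fixed price \cite{OAI26}, whose group is non-amenable of cost one and hence not treeable.

We do not obtain a characterization of $\G$ or $\Gcb$. Section \ref{sec:summary} records what remains open.

\section{Preliminaries}

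\subsection{Null sets}

We use the following results from \cite[Theorem 3.5 and Propositions 4.6, 4.7, 4.8, 4.11]{FKS22}.

\begin{thm}\label{thm:FKS}\leavevmode
\begin{enumerate}
\item If $E$ is compressible or smooth, then every outer action on $X/E$ has a class-bijective lift.
\item $\G$ and $\Gcb$ are closed under subgroups, and $\Gcb$ is closed under quotients.
\item The groups in $\G$ are treeable.
\end{enumerate}
\end{thm}

Let $E$ be \textbf{aperiodic}, i.e., have only infinite classes, and let $Z$ be the standard Borel space of its ergodic invariant probability measures. We write $\mu_z$ for the measure $z\in Z$. A Borel set is \textbf{null} if it is $\mu_z$-null for all $z$, and \textbf{a.e.} means off a null set. By Nadkarni's theorem, $E$ is compressible on invariant null sets. If $Z\neq\varnothing$, the ergodic decomposition is an invariant Borel map $\pi\colon X\to Z$ with $\mu_z(\pi^{-1}(z))=1$. An outer action of $G$ induces an action on $Z$, and $\pi$ is equivariant a.e.

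By Theorem \ref{thm:FKS}(1), to construct a lift or a class-bijective lift it suffices to do so a.e.\ on the aperiodic part. So in Sections 2--5 we assume that $E$ is aperiodic and $Z\ne\varnothing$. We discard countably many null sets without comment, after making them invariant under $E$ and the acting group.

\subsection{Spaces over $X$}

A \textbf{space over $X$} is a standard Borel space $Y$ with a countable-to-one Borel map $q\colon Y\to X$. Put $[y]=[q(y)]_E$ and
\[
\mu_z(A)=\int|A\cap q^{-1}(x)|\,d\mu_z(x)\qquad(A\subseteq Y).
\]
These measures are non-atomic, and for us they will always be finite. We write $\mu(A)=c$ or $\mu(A)\le c$ when this holds for every $\mu_z$. A Borel map $f$ between spaces over $X$ \textbf{covers} $g\in\Out_B(E)$ if $[f(y)]=g[y]$ for all $y$. By the Lusin--Novikov theorem and invariance, an injection $f$ covering $g$ satisfies $\mu_{gz}(f(A))=\mu_z(A)$.

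The next lemma is standard; compare \cite[Propositions 6.7, 6.9]{FKS22}.

\begin{lem}\label{lem:basic}
Let $Y,Y'$ be spaces over $X$.
\begin{enumerate}
\item (Splitting) If $t_n\colon Z\to[0,\infty)$ are Borel and $\sum_nt_n(z)\le\mu_z(Y)$, then there are disjoint Borel sets $Y_n\subseteq Y$ with $\mu_z(Y_n)=t_n(z)$ for all $z$.
\item (Comparison) If $\mu_z(Y)\le\mu_{gz}(Y')$ for all $z$, then a.e.\ there is a Borel injection $Y\to Y'$ covering $g$. If equality holds for all $z$, it is a.e.\ a bijection.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Assume $Y\subseteq[0,1]$. The Borel function $y\mapsto\mu_{\pi(q(y))}(Y\cap[0,y])$ sends each $\mu_z$ to Lebesgue measure on $[0,\mu_z(Y)]$. Pull back consecutive intervals of lengths $t_n(z)$.

(2) The relation $g[y]=[y']$ is a countable union of graphs of partial Borel injections. Going through these greedily gives a maximal Borel matching in it. By maximality and ergodicity, for each $z$ either the unmatched part of $Y$ is $\mu_z$-null or that of $Y'$ is $\mu_{gz}$-null. The first of these two measures is at most the second, with equality in the last case of the statement.
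\end{proof}

\subsection{Independent labels}

The following is a local, exact form of a theorem of Ab\'ert and Weiss \cite{AW13}.

\begin{lem}\label{lem:labels}
Let $Y,Y'$ be spaces over $X$, let $\mathcal P$ be a countable Borel partition of $Y'$, and let $f_1,\dots,f_k$ be bounded-to-one Borel maps into $Y$, each defined on a union of pieces of $\mathcal P$. Suppose that each $f_i$ is a countable union of maps covering elements of $\Out_B(E)$, and that $f_i(x)\ne f_j(x)$ for $i\ne j$. Let $\nu$ be a probability measure on a finite set $\Lambda$. Then there is a Borel map $\xi\colon Y\to\Lambda$ such that for all $z$ and all $P\in\mathcal P$ with $\mu_z(P)>0$, the functions $\xi\circ f_i$ defined on $P$ are independent with law $\nu$ under $\mu_z(\,\cdot\mid P)$.
\end{lem}
\begin{proof}
The graph on $Y$ joining $f_i(x)$ to $f_j(x)$, $i\neq j$, has bounded degree, so $Y$ has a finite partition into independent Borel sets $Y_1,Y_2,\dots$ \cite{KST99}. Refine $\mathcal P$ so that on each piece, each $f_i$ is injective, covers a single element, and maps into a single $Y_c$.

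We define $\xi$ on $Y_1,Y_2,\dots$ in turn. At step $c$, refine $\mathcal P$ by the values $\xi(f_i(x))$ defined so far. Partition $Y_c$ according to the finite set $\{(i,P):y\in f_i(P)\}$. Split each of these countably many parts in the proportions $\nu$, for all $\mu_z$ at once, and let $\xi$ record the splitting. For a current piece $P$, at most one $f_i$ maps $P$ into $Y_c$, and then $f_i(P)$ is a union of parts. So $\xi\circ f_i$ has law $\nu$ on $P$, that is, conditionally on the earlier labels.
\end{proof}

\section{Outer actions of amenable groups}\label{sec:amenable}

As in \cite{FSZ89,FKS22}, we build the lift by cutting tiles and joining them into larger ones. In place of quasi-tilings we use nested random tilings. These can be chosen canonically on all transitive $G$-sets, so we never have to select a subgroup from a conjugacy class.

\subsection{Random tilings}

\begin{lem}\label{lem:random}
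Let $G$ be amenable. Every transitive $G$-set $O$ carries a random linear order and random finite equivalence relations $R_0\subseteq R_1\subseteq\cdots$, where $R_0$ is equality and $\bigcup_nR_n=O^2$ almost surely. Their joint law is preserved by isomorphisms of $G$-sets, and on $G/H$ it is a Borel function of $H$.
\end{lem}
\begin{proof}
We use correlated sampling, as in \cite{Bro97,KT02}. Take F\o lner sets $A_n$ with $\sum_n|A_ng\triangle A_n|/|A_n|<\infty$ for all $g$. For $u\in O$ let
\[
K_n(u)=\{(v,j)\in O\times\N:1\le j\le|\{a\in A_n:au=v\}|\}.
\]
Then $|K_n(u)|=|A_n|$ and $|K_n(gu)\triangle K_n(u)|\le|A_ng\triangle A_n|$. Give the points of $O\times\N$ independent uniform labels in $[0,1]$, and let $c_n(u)$ be the point of $K_n(u)$ with the least label. The map $c_n$ is finite-to-one, since $c_n(u)=(v,j)$ implies $u\in A_n^{-1}v$. Also $c_n(gu)\ne c_n(u)$ has probability at most $|A_ng\triangle A_n|/|A_n|$. For $n\ge1$, let $u\mathrel{R_n}u'$ iff $c_k(u)=c_k(u')$ for all $k\ge n$. By Borel--Cantelli, $\bigcup_nR_n=O^2$. Order $O$ by further independent labels. The construction is Borel in $H$ when cosets are coded by their first elements in an enumeration of $G$.
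\end{proof}

\subsection{Lifts with prescribed stabilizers}

\begin{thm}\label{thm:stab}
Fix an outer action of an amenable group $G$. Let $z\mapsto H_z\le G$ be Borel, with $H_{gz}=gH_zg^{-1}$, and suppose that $H_z$ fixes $[x]$ for $\mu_z$-almost all $x$. Then a.e.\ there is a lift in which the stabilizer of $x$ is $H_{\pi(x)}$. In particular, a.e.\ there is a free lift.
\end{thm}
\begin{proof}
Note that $H_z$ fixes $z$, and we can assume that $H_{\pi(x)}$ fixes $[x]$ for all $x$. An \textbf{$n$-tile} $\omega$ consists of a point $z\in Z$, a finite set $A\subseteq G/H_z$ containing the \textbf{root} $H_z$, a linear order on $A$, and equivalence relations $R_0\subseteq\dots\subseteq R_n=A^2$ with $R_0$ equality. The $n$-tiles form a standard Borel space $\Omega_n$ with countable fibers over $Z$. Let $\mathbf p(\omega)$ be the probability, in Lemma \ref{lem:random} for $G/H_z$, that the $R_n$-class of the root with its induced structure is $\omega$.

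If $gH_z\in A$, let $g\omega$ be the image of $\omega$ under the $G$-isomorphism $G/H_z\to G/H_{gz}$ sending $gH_z$ to the root. This is a tile over $gz$, and we obtain a partial action of $G$ on $\Omega_n$ that preserves $\mathbf p$. Because of the order, $g\omega=\omega$ iff $g\in H_z$. The orbit of $\omega$ has $|A|$ elements, and exactly one of them, $\omega^*$, has its root as least point. Let $\rho\colon\Omega_{n+1}\to\Omega_n$ be restriction to the $R_n$-class of the root. Then $\mathbf p(\omega)=\sum_{\rho(\omega')=\omega}\mathbf p(\omega')$, and $\rho(g\omega')=g\rho(\omega')$ whenever the right side is defined.

We construct finite CBERs $L_0\subseteq L_1\subseteq\cdots$ on $X$ and Borel maps $\theta_n\colon X\to\Omega_n$, with $\theta_n(x)$ over $\pi(x)$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\mu_z(\theta_n^{-1}(\omega))=\mathbf p(\omega)$ for all $z$ and all $\omega$ over $z$;
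\item $\theta_n$ maps each $L_n$-class bijectively onto an orbit;
\item if $g\theta_n(x)$ is defined and $g\cdot_nx$ denotes its preimage in $[x]_{L_n}$, then $[g\cdot_nx]=g[x]$.
\end{enumerate}
Start with equality and $\theta_0=\pi$. Given stage $n$, the set $X_n=\{x:\theta_n(x)=\theta_n(x)^*\}$ is a transversal for $L_n$. Enumerate the fibers of $\Omega_{n+1}\to Z$ and $\Omega_n\to Z$ in a Borel way. By splitting, define $\theta_{n+1}$ on $X_n$ so that $\rho\theta_{n+1}=\theta_n$ and (i) holds for all $\omega\in\Omega_{n+1}$ with $\rho(\omega)=\rho(\omega)^*$. Extend it to $X$ by
\begin{equation}\label{eq:equivariant}
\theta_{n+1}(g\cdot_nx)=g\theta_{n+1}(x).
\end{equation}
Then (i) holds for all $\omega$, since $\mathbf p$ is invariant and $x\mapsto g\cdot_nx$ is an injection covering $g$.

Consider the $\omega\in\Omega_{n+1}$ with $\rho(\omega)=\rho(\omega)^*$ and $\omega\ne\omega^*$. Partition them into countably many Borel sets $Q$, on each of which the projection to $Z$ is injective and $\omega^*=g\omega$ for a fixed $g$. By (i) and comparison, there is a bijection $\theta_{n+1}^{-1}(Q)\to\theta_{n+1}^{-1}(gQ)$ covering $g$. By injectivity over $Z$, it maps each $\theta_{n+1}^{-1}(\omega)$ onto $\theta_{n+1}^{-1}(\omega^*)$. Let $L_{n+1}$ be generated by $L_n$ and these bijections. The $L_{n+1}$-class of a point $y\in X_{n+1}$ consists of exactly one $L_n$-class for each $R_n$-class of the tile $\theta_{n+1}(y)$. This gives (ii) and (iii).

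By \eqref{eq:equivariant}, the partial action $\cdot_{n+1}$ extends $\cdot_n$. By (i), the $\mu_z$-measure of the set where $g\cdot_nx$ is defined is the probability that $H_z\mathrel{R_n}gH_z$, which tends to $1$. So the union of the partial actions is a.e.\ an action. It is a lift by (iii), and it has the required stabilizers by (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:amenable}]
Let $H_z$ be the set of $g$ that fix $[x]$ for $\mu_z$-almost all $x$. By ergodicity, $H_{\pi(x)}$ is a.e.\ the stabilizer of $[x]$. Apply Theorem \ref{thm:stab}.
\end{proof}

\begin{cor}\label{cor:cb}
If $G$ is amenable or contains a non-abelian free group, then $G\in\Gcb$ iff $G$ is amenable.
\end{cor}
\begin{proof}
In the second case every countable group is a quotient of a subgroup of $G$. Since non-treeable groups exist, $G\notin\Gcb$ by Theorem \ref{thm:FKS}.
\end{proof}

\section{Outer actions of free groups}\label{sec:free}

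Let $\F$ be the free group on a finite set $S$. This section is devoted to the following result.

\begin{thm}\label{thm:free}
For every malnormal family $w_1,\dots,w_d$ in $\F$ there is $N$ with the following property. Let $\F\to\Out_B(E)$ be an outer action, with $E$ aperiodic, and let $T_j$ be a lift of $w_j$ all of whose orbits have at least $N$ points. Then a.e.\ there is a lift $\sigma$ of the action such that each $\sigma(w_j)$ is conjugate to $T_j$ by an element of $\Inn_B(E)$.
\end{thm}

\subsection{Towers}

A \textbf{segment} of a partial injection is a finite orbit that is not a cycle. Let $\tau\in\Aut_B(E)$. A \textbf{tower} of height $h$ with base $B$ is a disjoint union $B\sqcup\tau B\sqcup\dots\sqcup\tau^{h-1}B$. For $D\subseteq X$, let $\tau|D$ be the restriction of $\tau$ to $D\cap\tau^{-1}D$, viewed as a partial injection of $D$. A \textbf{gap} of $D$ is an orbit of $\tau|(X\setminus D)$.

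\begin{lem}\label{lem:towers}
For all $h\ge1$ and $0<\eta<1$ there is $N\ge h$, independent of $E$, with the following property. If all orbits of $\tau\in\Aut_B(E)$ have at least $N$ points, then there are Borel sets $\varnothing=D_0\subseteq D_1\subseteq\cdots$ with conull union and numbers $\gamma_n\in[2^{-n}/6,2^{-n}]$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\mu(D_{n+1}\setminus D_n)=\gamma_n$;
\item $\mu(D_n\setminus\tau^{\pm1}D_n)\le\eta\gamma_n$;
\item $\tau^tD_n\subseteq D_{n+1}$ for $|t|\le h$, and every gap of $D_n$ has at least $h$ points;
\item $D_{n+1}\setminus D_n$ contains a tower of height $h$ whose base $B_n$ has $\mu(B_n)\ge(1-\eta)\gamma_n/h$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a small $\beta>0$ and then a large $R$ so that
\[
b_0:=\sum_{j=0}^R\beta(1-\beta)^{jh+h-1}\ge(1-\eta/2)/h,
\]
and let $N=(R+1)h$. Lemma \ref{lem:labels} gives a set $M_0$ such that the events $\tau^tx\in M_0$, for $-Rh\le t<h$, are independent of probability $\beta$ under every $\mu_z$. Put $x\in B$ iff at least one of them occurs and the largest $t$ for which it does is divisible by $h$. Then $B$ is the base of a tower of height $h$, and $\mu(B)=b_0$.

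Fix an integer $K\ge72h/\eta$. We work first on the union of the infinite $\tau$-orbits, with each $\mu_z$ conditioned on this set. Repeated use of Lemma \ref{lem:labels} gives sets $M_1,M_2,\dots$ such that the events $\tau^tx\in M_k$, for $k\ge1$ and $0\le t\le kK$, together with the event $x\in B$, are independent, and $\tau^tx\in M_k$ has probability $1-\exp(-2^{-k}/(kK))\le2^{-k}/K$. For $n\ge1$ let
\[
D_n=\{x:\tau^tx\notin M_k\text{ whenever }k\ge n\text{ and }nh\le t<kK-nh\}.
\]
The windows for $t$ have length at least $K/2$ and shrink by $h$ at both ends as $n$ increases. This gives (iii). The probability of $D_n$ is $e^{-s_n}$, where
\[
s_n=\sum_{k\ge n}2^{-k}\Bigl(1-\frac{2nh}{kK}\Bigr)\le2^{1-n},
\qquad 2^{-n-1}\le s_n-s_{n+1}\le2^{-n}.
\]
So (i) holds with $\gamma_0=e^{-s_1}$ and $\gamma_n=e^{-s_{n+1}}-e^{-s_n}$. These numbers lie in the stated range and have sum $1$.

For $-1\le t<h$, exactly one of $\tau^tx,\tau^{t+1}x$ can lie in $D_n$ only if, for some $k\ge n$, one of two specified points lies in $M_k$. This has probability at most $2^{2-n}/K\le24\gamma_n/K$, which gives (ii). It also shows that $x,\dots,\tau^{h-1}x$ all lie in $D_{n+1}\setminus D_n$ with probability at least $(1-36h/K)\gamma_n\ge(1-\eta/2)\gamma_n$, independently of whether $x\in B$. Let $B_n$ be the set of such $x$ in $B$.

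For the finite orbits, take a Borel transversal and partition it according to the period of $x$ and the set $\{t:\tau^tx\in B\}$. Split each part in the proportions $\gamma_n$. Let $D_{n+1}\setminus D_n$ be the union of the orbits through the $n$th pieces, and let $B_n$ be its intersection with $B$. Then (i)--(iii) hold here too. On both parts of $X$, the set $B_n$ takes at least a fraction $(1-\eta/2)\gamma_n$ of $B$ under each $\mu_z$, which gives (iv).
\end{proof}

\begin{lem}\label{lem:packing}
Let $B$ be the base of a $\tau$-tower of height $h$, with $\mu(B)\ge b$. Let $Y$ be a space over $X$, and let $\phi$ be a partial Borel injection of $Y$ covering $\tau$ whose orbits are segments with at most $L<h$ points. If $\mu(Y)\le(h-L)b$, then a.e.\ there is a Borel injection $\iota$ of $Y$ into the tower, covering the identity, with $\iota\phi=\tau\iota$ on $\dom\phi$.
\end{lem}
\begin{proof}
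Put $l=h-L$. After adding one-point segments, we can assume that $\mu(Y)=lb$. Split the first points of the segments of each length into $l$ equal parts, indexed by $\Z/l\Z$, and let the index increase by one along $\phi$. This partitions $Y$ into sets $Y_k$, $k\in\Z/l\Z$, with $\mu(Y_k)=b$ and $\phi(Y_k\cap\dom\phi)=Y_{k+1}\cap\im\phi$. Hence
\[
\mu_z(Y_k\setminus\dom\phi)=\mu_{\tau z}(Y_{k+1}\setminus\im\phi).
\]
By comparison, $\phi$ extends to a permutation $\psi$ of $Y$ covering $\tau$ with $\psi(Y_k)=Y_{k+1}$, and there is an injection $\iota_0\colon Y_0\to B$ covering the identity.

The first point of a segment is $\psi^ky$ for unique $y\in Y_0$ and $0\le k<l$. Send its point $\phi^t\psi^ky=\psi^{k+t}y$ to $\tau^{k+t}\iota_0(y)$. Since $k+t<h$, the image determines $y$ and $k+t$, so this map is injective.
\end{proof}

\subsection{Lines and charts}

Conjugating $w_j$ and $T_j$, we can assume that the $w_j$ are cyclically reduced. Let $I$ be the disjoint union of the cycles $\Z/|w_j|\Z$, and attach to each $i\in I$ a letter $a_i\in S\cup S^{-1}$ so that on the $j$th cycle $w_j=a_{|w_j|-1}\cdots a_1a_0$. Each $i$ has a forward \textbf{ray} $(a_i,a_{i+1},\dots)$ and a backward ray $(a_{i-1}^{-1},a_{i-2}^{-1},\dots)$. These $2|I|$ sequences are reduced. They are distinct, because the family is malnormal and no nontrivial element of $\F$ is conjugate to its inverse. Fix $p\ge1$ such that
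\begin{equation}\label{eq:rays}
\text{each ray is determined by its first $p$ letters.}
\end{equation}

Choose lifts $\tau_i$ of the $a_i$ whose product around the $j$th cycle is $T_j$. Let $\hat X=X\times I$ and $\tau(x,i)=(\tau_ix,i+1)$. This is an automorphism of the CBER on $\hat X$ which is a copy of $E$ on each slice $X\times\{i\}$. Its orbits have at least $N$ points. For spaces over $\hat X$, the notation $\mu$ refers to this CBER, and so to each slice separately.

A \textbf{graph} is a space $V$ over $X$ with partial Borel injections $\sigma_a$ covering $a$, for $a\in S\cup S^{-1}$, such that $\sigma_{a^{-1}}=\sigma_a^{-1}$. A \textbf{slot} is a pair $(v,a)$ with $\sigma_a(v)$ undefined. On $\hat V=V\times I$, which is a space over $\hat X$, we have the partial injection
\[
\hat\sigma(v,i)=(\sigma_{a_i}(v),i+1),
\]
which covers $\tau$. Its orbits are called \textbf{lines}. They trace non-backtracking walks in $V$. If $(v,a_i)$ is a slot, we call $(v,i)$ a \textbf{terminal end} at this slot. If $(v,a_{i-1}^{-1})$ is a slot, we call $(v,i)$ an \textbf{initial end} at it. A one-point segment counts as having two ends. The ends at a slot $(v,a)$ correspond bijectively to the rays beginning with $a$.

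A \textbf{chart} on $D\subseteq\hat X$ is a Borel injection $U\colon D\to\hat V$ covering the identity, whose image is a union of lines, and which conjugates $\tau|D$ to $\hat\sigma|U(D)$. The lines outside $U(D)$ are \textbf{loose}. We say that the chart is \textbf{tidy} if every loose line is a segment with at most $4p$ points whose two ends are at different slots.

\subsection{The construction}

Each round below fills most slots, puts all loose lines into the chart, and closes the gaps between them with new vertices. Few new vertices are needed, and \eqref{eq:rays} keeps the new loose lines short.

\begin{proof}[Proof of Theorem \ref{thm:free}]
Constants in $O(\cdot)$ depend only on $S$ and the $w_j$, and all bounds are uniform in $z$. Let $\delta=1/(24|I|)$. Let $M$ be a large integer, to be specified in terms of $\delta$ and these constants, and put
\[
\eta=1/M,\qquad L=4pM+8p,\qquad h=LM.
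\]
Take $N$ from Lemma \ref{lem:towers}, and apply that lemma to $\tau$ to get $D_n\subseteq\hat X$ and $\gamma_n$.

We build an increasing sequence of graphs $V_n$ and tidy charts $U_n$ on $D_n$ such that
\begin{equation}\label{eq:size}
\mu(V_n)=\mu(D_n)+(1-\delta)\gamma_n,
\end{equation}
no vertex of $V_n$ has a slot in $V_{n+1}$, and $\hat V_n\subseteq U_{n+1}(D_{n+1})$. Let $V_0$ consist of isolated vertices. The empty chart is tidy because $a_i\ne a_{i-1}^{-1}$. Now suppose that $V_n$ and $U_n$ are given. By \eqref{eq:size}, the union of the loose lines has measure $(1-\delta)\gamma_n$. By Lemma \ref{lem:towers}(ii), the ends of the other lines have measure $O(\eta\gamma_n)$.

\medskip\noindent\emph{Step 1: filling most slots.}
For $s\in S$ let $I_s=\{i:a_i=s^{\pm1}\}$. The ends at a slot $(v,a)$ with $a=s^{\pm1}$ are indexed by $I_s$: the $i$th is the terminal end $(v,i)$ if $a=a_i$, and the initial end $(v,i+1)$ if $a=a_i^{-1}$. Filling slots $(v,s)$ and $(v',s^{-1})$ by setting $\sigma_s(v)=v'$ joins their $i$th ends for every $i\in I_s$.

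Let $Y$ be the space whose points are the loose segments, each placed over its first vertex, and the ends of the other lines. By tidiness, the ends at a slot determine distinct points of $Y$. So Lemma \ref{lem:labels} gives a labeling of $Y$ by $\{1,\dots,M\}$ such that, on the slots with any given letter, the labels of the ends are independent and uniform. The \textbf{type} of a slot is the vector $(c_i)_{i\in I_s}$, where $c_i$ is the label of the $i$th end if that end is terminal, and the label minus one if it is initial. Call a type \textbf{good} if all $c_i$ lie in $\{1,\dots,M-1\}$.

Since $\mu_z(V_n)$ is constant in $z$, we have $\mu_z(V_n\setminus\dom\sigma_s)=\mu_{sz}(V_n\setminus\im\sigma_s)$. Each good type takes the fraction $M^{-|I_s|}$ of each of these two sets. By comparison, match the $s$-slots of each good type with the $s^{-1}$-slots of the same type, by a bijection covering $s$. Add to $\sigma_s$ the matched pairs at which all ends belong to loose lines.

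The lines of the chart are unchanged. Along a loose line, the label increases by one from each old segment to the next. So every loose line is now a segment with at most $4pM$ points. If $I_s=\varnothing$, then all slots with letter $s^{\pm1}$ have been filled. Otherwise each such slot carried an end, so they had measure $O(\gamma_n)$, and at most a fraction $|I|/M$ of them had a type that is not good. The matched pairs that we did not add have measure $O(\eta\gamma_n)$. Thus the remaining slots, and hence the remaining ends, have measure $O(\eta\gamma_n)$.

\medskip\noindent\emph{Step 2: putting the loose lines into the chart.}
Prolong each loose segment by $4p$ auxiliary points at both ends, in a space over $\hat X$. The prolonged segments have at most $L$ points, and their union has measure at most $(1-\delta+O(\eta))\gamma_n$. For large $M$ this is at most $(1-\eta)^2\gamma_n=(h-L)(1-\eta)\gamma_n/h$. So Lemma \ref{lem:packing} embeds them, by a map $\iota$, in the tower inside $D_{n+1}\setminus D_n$.

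Let $D'$ be the union of $D_n$ and the images of the unprolonged segments, and extend $U_n$ to $D'$ by $\iota^{-1}$. The auxiliary points separate these images from each other and from $D_n$, so we get a chart $U$ on $D'$, whose image is all of $\hat V_n$. Using also Lemma \ref{lem:towers}(iii), we see that every gap of $D'$ has at least $4p$ points, and that $\tau^tD'\subseteq D_{n+1}$ for $|t|\le p$. Moreover $\mu(D_{n+1}\setminus D')=\delta\gamma_n$.

\medskip\noindent\emph{Step 3: closing the gaps.}
At each slot $(v,a)$ attach a new \textbf{tree}. It has one vertex, over the class $b_k\cdots b_1[v]$, for every reduced sequence $(b_1,\dots,b_k)$ with $b_1=a$ and $1\le k\le p$. This vertex is the image under $\sigma_{b_k}$ of the vertex for $(b_1,\dots,b_{k-1})$, or of $v$ if $k=1$. The vertices of $V_n$ now have no slots. Each end has been prolonged by $p$ steps along its ray to a leaf, and by \eqref{eq:rays} different ends reach different leaves. Extend $U$ along these prolongations to a chart on $D''=\bigcup_{|t|\le p}\tau^tD'$.

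For each $(x,i)\in D_{n+1}\setminus D''$, add a new vertex $v$ over $x$ and set $U(x,i)=(v,i)$. Whenever $(x,i)$ and $\tau(x,i)$ lie in $D_{n+1}$ but not both in $D''$, add an $a_i$-edge from the vertex of the first to that of the second. These edges form disjoint paths and cycles, which we call \textbf{bridges}. A bridge meets the earlier graph only at its endpoints, and only in leaves. Each leaf meets at most one bridge edge, and that edge continues the ray leading to the leaf. Since rays are reduced, the $\sigma_a$ are still partial injections.

If $y\in D_{n+1}$ and $\tau y\notin D_{n+1}$, then the only possible edge at the vertex of $U(y)$ is the one coming from $\tau^{-1}y$, so $U(y)$ is a terminal end. The same holds in the other direction. Hence $U$ is a chart on $D_{n+1}$. Call it $U_{n+1}$.

We check that it is tidy. Loose lines avoid $V_n$, since $\hat V_n$ is in the image of the chart. Suppose that a line, starting from $(v,i')$, runs along $p$ consecutive edges of a bridge. The line of the chart that defines this bridge passes through some $(v,i)$, and the forward ray of $i'$ agrees for $p$ letters with a ray of $i$. By \eqref{eq:rays} we get $i'=i$, so the line is not loose. Now a bridge that joins two leaves has more than $2p$ edges, because the gaps of $D'$ have at least $4p$ points, and a closed bridge has at least $N$ edges. So a loose line lies either in a subpath of a bridge with fewer than $p$ edges, or in the union of one tree with the first $p-1$ edges of the bridges at its leaves. This union is again acyclic. Hence the line traces a simple path with at most $4p$ vertices. Its two slots are at different vertices, unless it is a single point $(v,i)$, in which case they differ because $a_i\ne a_{i-1}^{-1}$.

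Finally, the trees have measure $O(\eta\gamma_n)$, which is at most $\delta\gamma_n$ for large $M$. The other new vertices have measure at most $|I|\delta\gamma_n=\gamma_n/24\le\gamma_{n+1}/2$. By \eqref{eq:size}, the whole graph has measure at most $\mu(D_{n+1})+\gamma_{n+1}/2$. Add isolated vertices to obtain $V_{n+1}$ satisfying \eqref{eq:size}. This completes the induction.

\medskip
On $V=\bigcup_nV_n$ the $\sigma_a$ are permutations, so they define an action $\sigma$ of $\F$ in which $\sigma(g)$ covers $g$. The union of the $U_n$ is a.e.\ a bijection $\hat X\to\hat V$ conjugating $\tau$ to $\hat\sigma$. Its slice at position $0$ of the $j$th cycle is a bijection $X\to V$ that covers the identity and conjugates $T_j$ to $\sigma(w_j)$. Use any one of these bijections to transfer $\sigma$ to $X$.
\end{proof}

\section{Outer actions of non-amenable groups}\label{sec:groups}

\subsection{Finite extensions and large torsion}

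\begin{prop}\label{prop:index}
Let $H\in\G$ be a normal subgroup of finite index in $G$. Then every outer action of $G$ has a.e.\ a lift admitting an equivariant Borel map $X\to G/H$. Consequently, every group with a finite index subgroup in $\G$ is in $\G$.
\end{prop}
\begin{proof}
Choose $Y\subseteq X$ with $\mu(Y)=1/[G:H]$. By ergodicity $Y$ meets a.e.\ class, and by comparison each element of $H$ is covered by a Borel permutation of $Y$. So $H$ has an outer action on the restriction of $E$ to $Y$. Lift it. The induced $G$-space $G\times_HY$ is a space over $X$ with $[(g,y)]=g[y]$. It has measure $1$ and maps equivariantly to $G/H$. Identify it with $X$ by comparison. For the last assertion, pass to the normal core using Theorem \ref{thm:FKS}(2).
\end{proof}

\begin{thm}\label{thm:torsion}
Let $w_1,\dots,w_d$ and $N$ be as in Theorem \ref{thm:free}. If all $n_j\ge N$, then $\langle S\mid w_1^{n_1},\dots,w_d^{n_d}\rangle\in\G$.
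\end{thm}
\begin{proof}
An outer action of this group gives one of $\F$, and, through $w_j$, one of $\Z/n_j\Z$. By Theorem \ref{thm:stab}, $w_j$ has a.e.\ a lift $T_j$ whose orbits all have exactly $n_j$ points. The lift $\sigma$ given by Theorem \ref{thm:free} then satisfies $\sigma(w_j)^{n_j}=1$.
\end{proof}

\begin{cor}\label{cor:coxeter}
A Coxeter group of rank $r$ whose exponents are large enough in terms of $r$ is in $\G$.
\end{cor}
\begin{proof}
Its subgroup of elements of even length has generators $b_i=s_is_r$, $i<r$, and defining relators $b_i^{m_{ir}}$ and $(b_ib_j^{-1})^{m_{ij}}$, $i<j<r$, where those with infinite exponent are omitted. The $b_i$ and $b_ib_j^{-1}$ form a malnormal family, as one sees in the abelianization. Apply Theorem \ref{thm:torsion} and Proposition \ref{prop:index}.
\end{proof}

\subsection{Graphs of groups}

The treatment of finite edge groups below follows \cite[Proposition 1.5]{Pop21}.

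\begin{thm}\label{thm:graphs}
Let $G$ be the fundamental group of a countable graph of groups in which each vertex is assigned one of the following kinds:
\begin{enumerate}
\item[(A)] its group is amenable;
\item[(R)] it has finite degree, and its group is residually finite and in $\G$;
\item[(F)] it has finite degree, its group is free of finite rank, and the incident edge groups, one for each edge end, are infinite cyclic with generators forming a malnormal family.
\end{enumerate}
If every edge with infinite group has an endpoint of kind (F), then $G\in\G$.
\end{thm}
\begin{proof}
Subdivide each edge with both ends of kind (F) by a vertex of kind (A) with group $\Z$. Present $G$ by the vertex groups $G_v$ and stable letters $t_e$, where $t_e=1$ on a spanning tree. Fix an outer action. It suffices to find lifts $\sigma_v$ of the $G_v$ such that for each edge $e$, some lift $U_e$ of $t_e$ conjugates one of the two resulting actions of $G_e$ to the other. Indeed, by conjugating the $\sigma_v$ by inner automorphisms, working outwards from a root, we can then make $U_e=1$ on the spanning tree, and all the relations of $G$ hold.

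For $v$ of kind (A), take a free lift by Theorem \ref{thm:stab}. For $v$ of kind (R), choose a finite quotient of $G_v$ in which the finite incident edge groups embed, and in which each generator of an infinite one has order at least the constant $N$ of the adjacent vertex of kind (F). Take the lift given by Proposition \ref{prop:index} for this quotient. For $v$ of kind (F), transport the actions of its edge groups from the neighbors by arbitrary lifts of the $t_e$, and apply Theorem \ref{thm:free}. This provides $U_e$ for all edges with infinite group.

If $G_e$ is finite, both of its actions are free. A free lift of $G_e$ has a transversal of measure $1/|G_e|$ under every $\mu_z$: split any transversal into equal parts indexed by $G_e$, and move each part by its index. By comparison there is a bijection covering $t_e$ between two such transversals. Its equivariant extension is $U_e$.
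\end{proof}

\begin{proof}[Proof of Theorem \ref{main:groups}]
Items (1), (2), (5) and (6) have been proved.

For (4), choose in each vertex group representatives of the conjugacy classes of maximal cyclic subgroups that contain an incident edge group. Their generators form a malnormal family. Attach a new cyclic vertex along each of them, and slide the old edges to the new vertices. The cyclic vertices and old edges form connected subgraphs. The fundamental group of each commensurates an infinite cyclic subgroup of a torsion-free hyperbolic group, so it is cyclic. Collapse these subgraphs and apply Theorem \ref{thm:graphs}.

For (3), recall that the boundary curves of a compact surface with boundary and negative Euler characteristic form a malnormal family. So by Theorem \ref{thm:graphs}, gluing such a surface along its boundary to elements of infinite order in residually finite members of $\G$ gives a member of $\G$. A closed surface group is amenable or has a finite index subgroup as in (4), so it is in $\G$. By Sela's theorem \cite{Sel06} (see also \cite{GLS20}), a finitely generated elementarily free group is a hyperbolic tower. In particular, it is obtained from free groups and surface groups by finitely many free products, passages to subgroups and gluings of this form, with all groups along the way residually free. Clearly $\G$ is closed under free products, so we are done.
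\end{proof}

\section{Bernoulli shifts of Coxeter groups}\label{sec:bernoulli}

Let $W$ be as in Theorem \ref{main:coxeter}, with $r\ge9$ and $3\le m<\infty$, and let $S=\{s_1,\dots,s_r\}$. In this section $X=2^W$ carries the left shift action, $\mu$ is the uniform product measure, and a.e.\ refers to $\mu$. We show that $\Z/2\Z$-valued cocycles with small support are coboundaries, which is incompatible with a treeing.

The underlying principle is that sparse factors of iid are nearly hyperfinite, proved for exact groups by Fr\k{a}czyk \cite{Fra25}; see also \cite{CMP25}. We prove the estimate we need directly, by an entropy argument in the spirit of \cite{CHV20,Fra25}.

\subsection{Information}

\begin{lem}\label{lem:J}
To each clopen $A\subseteq X$ one can assign a nonnegative $J(A)\in\ell^1(W)$ so that:
\begin{enumerate}
\item $J(gA)(gu)=J(A)(u)$;
\item $\|J(A)\|_1=\mu(A)\log(1/\mu(A))$;
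\item if $A=A_1\sqcup\dots\sqcup A_k$, then $\|J(A)-\sum_iJ(A_i)\|_1\le\mu(A)\log k$.
\end{enumerate}
\end{lem}
\begin{proof}
Order $W$ randomly by independent uniform labels. Let $Q_u$ be the conditional probability of $A$ given the coordinates before $u$, and $P_u$ the conditional probability given these and the coordinate $u$. Put
\[
J(A)(u)=\mathbb E[P_u\log P_u-Q_u\log Q_u]=\mathbb E[P_u\log(P_u/Q_u)].
\]
This is equivariant, and nonnegative by Jensen's inequality. It vanishes off the finite set of coordinates on which $A$ depends, and its sum telescopes to give (2). The log-sum inequality gives $J(A)\le\sum_iJ(A_i)$ pointwise. So the norm in (3) equals $\sum_i\mu(A_i)\log(\mu(A)/\mu(A_i))\le\mu(A)\log k$.
\end{proof}

\subsection{Small cocycles}

We need some standard facts on Coxeter groups \cite[Chapter 4]{Dav08}. The Cayley graph has edges $\{v,vs\}$. The set $\Des(v)=\{s\in S:|vs|<|v|\}$ generates a finite subgroup. Since $m\ge3$, any three generators generate an infinite group, so $|\Des(v)|\le2$. For $s\neq t$, each coset of $\langle s,t\rangle$ spans a $2m$-cycle, called a \textbf{face}. It has a unique shortest vertex, namely its only vertex $v$ with $s,t\notin\Des(v)$.

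Let $\Up(v)$ be the set of edges $\{v,vs\}$ with $s\notin\Des(v)$. Let $\Far(v)$ list, for each face with shortest vertex $v$, the edges of that face not containing $v$. An edge $\{u,us\}$ with $|u|<|us|$ lies in $\Up(v)$ only for $v=u$. It occurs at most twice in all the lists $\Far(v)$ together, because $u$ is the shortest vertex of $u\langle s,t\rangle$ unless $t\in\Des(u)$.

By a \textbf{cocycle} we mean a measurable cocycle $c$ from the orbit equivalence relation to $\Z/2\Z$. Put $\|c\|=\sum_{s\in S}\mu\{x:c(x,sx)=1\}$. Call $c$ \textbf{locally minimal}, as in \cite{KKL16}, if for a.e.\ $x$ there are at most $r/2$ generators $s$ with $c(x,sx)=1$.

\begin{prop}\label{prop:gap}
There is $\eps_0>0$ such that every cocycle with $\|c\|<\eps_0$ is a coboundary.
\end{prop}
\begin{proof}
We first make $c$ locally minimal. Take a finite Borel coloring of the Schreier graph on the free part of $X$, and cycle through the colors. At each step add the coboundary of $1_B$, where $B$ is the set of points of the current color at which local minimality fails. This lowers $\|c\|$ by at least $\mu(B)$. By Borel--Cantelli, a.e.\ point lies in only finitely many of these sets. So in the limit we get a locally minimal cocycle, cohomologous to $c$, of no larger norm. It remains to bound $\|c\|$ from below when $c$ is locally minimal and nonzero. Constants in $O(\cdot)$ now depend only on $r$ and $m$.

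For an edge $e=\{u,v\}$ let $C_e=\{x:c(u^{-1}x,v^{-1}x)=1\}$, so that $C_{ge}=gC_e$. Approximate each $C_{\{1,s\}}$ by an $s$-invariant clopen set, and translate to get clopen sets $A_e$ with $A_{ge}=gA_e$. Let $\eps=\sum_s\mu(A_{\{1,s\}})$.

Let $\mathcal E_v$ be the set of edges of the faces containing $v$. For an atom $P$ of the partition generated by $(A_e)_{e\in\mathcal E_v}$, let $\mathcal E(P)=\{e\in\mathcal E_v:P\subseteq A_e\}$. Call $P$ \textbf{admissible} at $v$ if $\mathcal E(P)$ has at most $r/2$ edges containing $v$, and an even number of edges in each face containing $v$. The sets $C_e$ obey these constraints a.e. So with a close enough approximation, $0<\eps\le2\|c\|$ and the inadmissible atoms have measure at most $\eps^2$. Put
\[
\Delta_v=\sum_{e\in\mathcal E_v}\Bigl|J(A_e)-\sum_{P\subseteq A_e\text{ admissible at }v}J(P)\Bigr|.
\]
By Lemma \ref{lem:J} and the inequality $t\log(1/t)\le\sqrt t$, we have $\|\Delta_1\|_1=O(\eps)$ and $\Delta_v(1)=\Delta_1(v^{-1})$.

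Let $P$ be admissible at $v$, and let $k=|\mathcal E(P)\cap\Up(v)|$. Since $k\le\lfloor r/2\rfloor$ and $r\geq 9$, at least $k(r-2-k)\ge3k$ faces with shortest vertex $v$ have exactly one of their two edges at $v$ in $\mathcal E(P)$. By parity each of them has another edge in $\mathcal E(P)$. So at least $3k$ entries of $\Far(v)$ lie in $\mathcal E(P)$. Multiplying by $J(P)(1)$ and summing over the admissible $P$ gives
\[
3\sum_{e\in\Up(v)}J(A_e)(1)\le\sum_{e\in\Far(v)}J(A_e)(1)+O(\Delta_v(1)).
\]
Summing over $v\in W$, we get $3\Sigma\le2\Sigma+O(\eps)$, where $\Sigma$ is the finite quantity
\[
\Sigma=\sum_eJ(A_e)(1)=\frac12\sum_{s\in S}\|J(A_{\{1,s\}})\|_1\ge\frac\eps2\log\frac1\eps.
\]
Thus $\log(1/\eps)\le O(1)$, which bounds $\eps$, and hence $\|c\|$, from below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:coxeter}]
For large $m$, the group $W$ is in $\G$ by Corollary \ref{cor:coxeter}, and so it is treeable by Theorem \ref{thm:FKS}(3).

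Suppose that its Bernoulli shift has a treeing on an invariant conull set. Every measurable $\Z/2\Z$-valued function on the edges of the treeing extends uniquely to a cocycle. Let $c(x,gx)$ be the parity of $|g|$, and fix a uniformly distributed Borel function $\kappa\colon X\to[0,1]$. Let $c_t$ be the cocycle that agrees with $c$ on the edges of the treeing whose endpoints both have $\kappa\le t$, and vanishes on its other edges. Then $c_0=0$ a.e.\ and $c_1=c$. The path from $x$ to $sx$ in the treeing is finite, so $t\mapsto c_t$ is continuous for $\|\cdot\|$ by dominated convergence. Hence $c$ is a finite sum of cocycles of norm less than $\eps_0$, and so it is a coboundary by Proposition \ref{prop:gap}. This means that some measurable set $B$ satisfies $sB=X\setminus B$ a.e.\ for all $s\in S$. Then $B$ has measure $1/2$ and is invariant under the infinite subgroup of elements of even length, which is impossible since the shift is mixing.
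\end{proof}

\section{Summary of lifting results}\label{sec:summary}

Together with \cite{FKS22}, the results above give the following picture.
\begin{itemize}
\item $\Gcb$ contains every amenable group (Theorem \ref{main:amenable}). Any other member is a non-amenable treeable group without non-abelian free subgroups (Corollary \ref{cor:cb}).
\item $\G$ is invariant under commensurability (Proposition \ref{prop:index}).
\item $\G$ contains the quotients of free groups by large powers of a malnormal family (Theorem \ref{thm:torsion}) and the graphs of groups in Theorem \ref{thm:graphs}.
\item The upper bound ``treeable'' for $\G$ cannot be improved to ``strongly treeable'' (Theorem \ref{main:coxeter}).
\end{itemize}

\begin{prob}
Is every treeable group in $\G$? Is every group in $\Gcb$ amenable?
\end{prob}

\begin{thebibliography}{CGMT26}
\bibitem[AW13]{AW13} M. Ab\'ert and B. Weiss, Bernoulli actions are weakly contained in any free action, \emph{Ergodic Theory Dynam. Systems} 33 (2013).
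\bibitem[Alo14]{Alo14} J. Alonso, Measure free factors of free groups, \emph{Groups Geom. Dyn.} 8 (2014).
\bibitem[Bro97]{Bro97} A. Z. Broder, On the resemblance and containment of documents, in \emph{Compression and Complexity of Sequences}, 1997.
\bibitem[BTW07]{BTW07} M. R. Bridson, M. Tweedale and H. Wilton, Limit groups, positive-genus towers and measure-equivalence, \emph{Ergodic Theory Dynam. Systems} 27 (2007).
\bibitem[CGMT26]{CGMT26} C. T. Conley, D. Gaboriau, A. S. Marks and R. D. Tucker-Drob, One-ended spanning subforests and treeability of groups, arXiv:2104.07431v3, 2026.
\bibitem[CHV20]{CHV20} E. Cs\'oka, V. Harangi and B. Vir\'ag, Entropy and expansion, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 56 (2020).
\bibitem[CMP25]{CMP25} E. Cs\'oka, P. Mester and G. Pete, Quantitative indistinguishability and sparse and dense clusters in factor of IID percolations, arXiv:2512.07740.
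\bibitem[Dav08]{Dav08} M. W. Davis, \emph{The Geometry and Topology of Coxeter Groups}, Princeton Univ. Press, 2008.
\bibitem[FKS22]{FKS22} J. R. Frisch, A. S. Kechris and F. Shinko, Lifts of Borel actions on quotient spaces, \emph{Israel J. Math.} 251 (2022); arXiv:2011.01395.
\bibitem[Fra25]{Fra25} M. Fr\k{a}czyk, Infinitesimal containment and sparse factors of iid, arXiv:2512.09301.
\bibitem[FSZ89]{FSZ89} J. Feldman, C. E. Sutherland and R. J. Zimmer, Subrelations of ergodic equivalence relations, \emph{Ergodic Theory Dynam. Systems} 9 (1989).
\bibitem[Gab00]{Gab00} D. Gaboriau, Co\^ut des relations d'\'equivalence et des groupes, \emph{Invent. Math.} 139 (2000).
\bibitem[Gab05]{Gab05} D. Gaboriau, Examples of groups that are measure equivalent to the free group, \emph{Ergodic Theory Dynam. Systems} 25 (2005).
\bibitem[GLS20]{GLS20} V. Guirardel, G. Levitt and R. Sklinos, Towers and the first-order theories of hyperbolic groups, preprint, 2020.
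\bibitem[KKL16]{KKL16} T. Kaufman, D. Kazhdan and A. Lubotzky, Isoperimetric inequalities for Ramanujan complexes and topological expanders, \emph{Geom. Funct. Anal.} 26 (2016).
\bibitem[KST99]{KST99} A. S. Kechris, S. Solecki and S. Todorcevic, Borel chromatic numbers, \emph{Adv. Math.} 141 (1999).
\bibitem[KT02]{KT02} J. Kleinberg and \'E. Tardos, Approximation algorithms for classification problems with pairwise relationships, \emph{J. ACM} 49 (2002).
\bibitem[Lyn90]{Lyn90} R. C. Lyndon, Words and infinite permutations, in \emph{Mots}, Herm\`es, 1990.
\bibitem[Myc87]{Myc87} J. Mycielski, Representations of infinite permutations by words, \emph{Proc. Amer. Math. Soc.} 100 (1987).
\bibitem[OAI26]{OAI26} OpenAI, A group without fixed price, preprint, github.com/openai/math, 2026.
\bibitem[Pop21]{Pop21} S. Popa, On the vanishing cohomology problem for cocycle actions of groups on II$_1$ factors, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).
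\bibitem[PSV20]{PSV20} S. Popa, D. Shlyakhtenko and S. Vaes, Classification of regular subalgebras of the hyperfinite II$_1$ factor, \emph{J. Math. Pures Appl.} 140 (2020).
\bibitem[Sel06]{Sel06} Z. Sela, Diophantine geometry over groups VI: the elementary theory of a free group, \emph{Geom. Funct. Anal.} 16 (2006).
\end{thebibliography}

\end{document}
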